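# Singular cones of the one-phase problem and free boundary minimal surfaces with injective Gauss map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a domain of $S^2$ has first Dirichlet eigenvalue $2$ and that its first eigenfunction has constant normal derivative. The domain is then the link of a homogeneous solution of the one-phase problem in $\mathbb R^3$. Unless it is a hemisphere, it is also the Gauss image of a branched free boundary minimal surface in $B^3$. Such domains were known with one, two, or a large number of boundary curves. We prove that they exist with any number of boundary curves, and with the symmetries of each Platonic solid. In every dimension $d\ge3$, we also obtain homogeneous solutions whose symmetry group is finite.

## 1. Introduction and statement of the result.

This paper is devoted to the domains $\Omega\subset S^2$ which carry a solution of
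$$\Delta u+2u=0,\quad u>0\ \text{ in }\Omega,\qquad u=0,\quad|\nabla u|=1\ \text{ on }\partial\Omega. \tag{1.1}$$
Extend $u$ by $0$ and set $U(x)=|x|\,u(x/|x|)$. Then $U$ is a homogeneous solution of the *one-phase problem*
$$\Delta U=0\ \text{ in }\{U>0\},\qquad|\nabla U|=1\ \text{ on }\partial\{U>0\}\setminus\{0\}, \tag{1.2}$$
that is, a model for the singularities of this problem. Moreover, when $u$ is not linear, the restriction of $\nabla U$ to $\Omega$ is a branched minimal surface in the unit ball $B^3$. It meets $S^2$ orthogonally and its Gauss map is the inclusion of $\Omega$ (see [NP]).

The simplest example is the hemisphere. The next one is the band of H. W. Alt and L. Caffarelli [AC], which is the Gauss image of the critical catenoid. D. Parise and J. Zhu [PZ] have recently proved that this band is the only annulus carrying a solution of (1.1); see also [Sou].

For *embedded* free boundary minimal surfaces of genus $0$ with $n$ boundary curves, two methods are available. A. Folha, F. Pacard and T. Zolotareva [FPZ] used gluing, which requires $n$ to be large. Eigenvalue optimization [FS], [KKMS] reaches every $n$. These surfaces do not solve (1.1) when $n\ge3$, because their Gauss map is not injective. For (1.1) itself, C. Hines, J. Kolesar and P. McGrath [HKM] answered a question of D. Jerison and N. Kamburov by constructing solutions with $n$ boundary curves, for all $n$ large enough. To our knowledge, no solution was known with three boundary curves, or with any other given small number $n\ge3$.

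We give a variational construction which works for all $n$. Let $\mathfrak S_n\subset O(3)$ be the symmetry group of a right prism over a regular $n$-gon inscribed in the equator (for $n=2$, the group generated by the three coordinate reflections).

**Theorem 1.1.** *For every $n\ge2$, problem (1.1) has a solution on an $\mathfrak S_n$-invariant domain $\Omega_n$ whose complement consists of $n$ disjoint closed discs. These discs have analytic boundaries of positive geodesic curvature, and each contains one vertex of the $n$-gon. As $n$ tends to infinity, $S^2\setminus\Omega_n$ converges to the equator.*

*The same existence statement holds with the $n$-gon replaced by any of the five Platonic solids, the cuboctahedron or the icosidodecahedron, and $\mathfrak S_n$ by the symmetry group of the solid.*

The rigidity proved in [PZ] therefore fails as soon as there are three boundary curves.

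**Corollary 1.2.** *For every $n\ge2$, there is a branched free boundary minimal surface in $B^3$ of genus $0$, with $n$ boundary components and injective Gauss map. It has $2n-4$ branch points, counted with multiplicity.*

By a theorem of R. Souam [Sou], the branch points cannot be avoided when $n\ge3$.

Our second result concerns (1.2) in $\mathbb R^d$. For $d\ge5$, all the homogeneous solutions we know of are cylinders or come from isoparametric foliations [Hon], [FTZ]. Let $k^*$ be the least dimension in which (1.2) has a non-flat homogeneous minimizer. One has $5\le k^*\le7$ by [JS] and [DJ], and the preprint [O] gives $k^*=7$.

**Theorem 1.3.** *Let $d\ge3$ and let $\Gamma\subset O(d)$ be an irreducible finite reflection group. There is a continuous, $\Gamma$-invariant, $1$-homogeneous function $U\ge0$ on $\mathbb R^d$, harmonic in $\{U>0\}$, whose symmetry group in $O(d)$ is finite and which has the following property. Outside a closed set of dimension at most $d-1-k^*$, the set $S^{d-1}\cap\partial\{U>0\}$ is an analytic hypersurface of $S^{d-1}$ along which $|\nabla U|=1$. If $d\le k^*$, the exceptional set is empty, so that $U$ solves (1.2) with an isolated singularity at the origin.*

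To prove Theorem 1.1, we maximize the area of convex holes under an upper bound on the first eigenvalue. The main point is to show that the convexity constraint is not active. Working among convex sets and testing at exposed points is in the spirit of A. Henrot and H. Shahgholian [HS]. The subharmonicity of $|\nabla U|^2$ and its link with convexity are classical [CJK]. Lemma 4.2 is the continuity principle of potential theory [Ran]. Theorem 1.3 adapts to a symmetric setting the approach of [BL], [LS] to eigenvalue minimization.

We do not prove uniqueness, and we do not know whether $\Omega_n$ is the domain of [HKM] for large $n$. Nor do our results settle the two main open questions on embedded surfaces, namely the Fraser–Li conjecture in positive genus and the characterization of the critical catenoid by its index.

## 2. Plan of the paper.

In section 3 we solve a maximization problem among convex holes and show that the holes do not touch. In section 4 we describe the gradient of the eigenfunction near a convex hole, with no smoothness assumption. In section 5 we bound this gradient at extreme points by cutting off small caps. In section 6 the maximum principle shows that it is constant along the boundary, which gives Theorem 1.1 and Corollary 1.2. Section 7, which is independent of sections 4 to 6, contains the proof of Theorem 1.3.

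## 3. A maximization problem for convex holes

Let $\Gamma\subset O(3)$ be a finite reflection group which fixes no nonzero vector. Its mirrors tile $S^2$ by triangles whose sides have length at most $\pi/2$. Fix a tile $T$, with vertices $p,p',p''$. Let $\Gamma_p$ be the stabilizer of $p$ and set $C=\Gamma_pT$. The cell $C$ lies in the closed hemisphere centered at $p$. Its boundary is the $\Gamma_p$-orbit of the side $[p',p'']$, and its images under $\Gamma$ tile the sphere.

We prove the following more general statement.

**Theorem 3.1.** *For every $\lambda\in(0,2]$, there is a $\Gamma_p$-invariant closed disc $K\subset\operatorname{int}C$, with $p\in\operatorname{int}K$, which has the following properties. The curve $\partial K$ is analytic with positive geodesic curvature. The domain $\Omega=S^2\setminus\Gamma K$ has first Dirichlet eigenvalue $\lambda$, and the gradient of its first eigenfunction has constant norm along $\partial\Omega$.*

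Fix $\lambda\in(0,2]$ and write
$$Q(v,w)=\int_{S^2}\big(\nabla v\cdot\nabla w-\lambda vw\big),\qquad Q(v)=Q(v,v).$$
A subset of $S^2$ is called convex if it is the trace of a closed convex cone. A convex $\Gamma_p$-invariant set $K\subset C$ is *admissible* if there is a nonzero $v\in H^1(S^2)$ which vanishes almost everywhere on $\Gamma K$ and satisfies $Q(v)\le0$.

**Lemma 3.1.** *There is an admissible set $K$ of largest area, and $p\in\operatorname{int}K$.*

*Proof.* Points have zero capacity, so small discs centered at $p$ are admissible. Take a maximizing sequence $K_j$, with functions $v_j$ normalized in $L^2$. Along a subsequence, $K_j$ converges in the Hausdorff sense to a convex set $K$, and $\mathbf 1_{K_j}\to\mathbf 1_K$ almost everywhere. Also $v_j\to v$ weakly in $H^1$ and strongly in $L^2$. Hence $K$ is admissible and has maximal, positive area.

The average of the $\Gamma_p$-orbit of an interior point of $K$ is a positive multiple of $p$. So $p\in\operatorname{int}K$. ∎

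From now on, $K$ denotes this maximizer.

**Lemma 3.2.** *The set $K$ does not meet $\partial C$.*

*Proof.* Otherwise $K$ contains a point $x\in[p',p'']$, and the arc $[p,x)$ lies in $\operatorname{int}K$. Let $v$ be as in the definition of admissibility. Replacing $v$ by $(\sum_\gamma v^2\circ\gamma)^{1/2}$, we may assume that it is $\Gamma$-invariant.

The arc $[p,x]$ cuts $T$ into two triangles, one of which may be degenerate. On one of them, say the one with vertices $p,p',x$, the function $v$ is nonzero and has Rayleigh quotient at most $\lambda$. Let $w$ be equal to $v$ on this triangle and to $0$ on the rest of $T$. Then $w\in H^1(T)$, and its trace on $[p,p'']$ vanishes.

Extend $w$ by reflection to $\Gamma_{p'}T$, and then by zero. We obtain an element of $H^1_0$ of the hemisphere centered at $p'$, with Rayleigh quotient at most $2$. It must be a multiple of the first eigenfunction of this hemisphere. This is impossible, since it vanishes near $p$. ∎

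Thus the holes $\gamma K$ are disjoint, and $\Omega=S^2\setminus\Gamma K$ is a connected Lipschitz domain. Also, $K$ lies in the open hemisphere centered at $p$, so it is a planar convex body in the gnomonic chart at $p$.

Choose a smooth $\Gamma$-equivariant vector field $V$ which, near $K$, generates the dilations of this chart. Let $F_t$ be its flow. For small $t$, the map $F_t$ sends convex subsets of $K$ to convex subsets of $C$. For $v\in H^1(S^2)$ and $A$ measurable,
$$Q(v\circ F_t^{-1})=Q(v)+t\,q(v)+O(t^2\|v\|^2_{H^1}),\qquad|F_t(A)|=|A|+t\int_A\operatorname{div}V+O(t^2), \tag{3.1}$$
where
$$q(v)=\int_{S^2}\Big((|\nabla v|^2-\lambda v^2)\operatorname{div}V-2\,\nabla_{\nabla v}V\cdot\nabla v\Big).$$
Let $\nu$ be the unit normal to $\partial\Omega$ which points into $\Omega$. Since $p\in\operatorname{int}K$, we have $V\cdot\nu>0$ almost everywhere. Hence
$$J:=\int_{\Gamma K}\operatorname{div}V=\int_{\partial\Omega}V\cdot\nu\,ds>0.$$

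The first eigenvalue of $\Omega$ is exactly $\lambda$, since otherwise $F_t(K)$ would be admissible for small $t>0$. Let $u>0$ be a first eigenfunction, extended by $0$. It is continuous and $\Gamma$-invariant, and $Q(u)=0$. We define
$$\Lambda:=q(u)/J.$$

## 4. The gradient of the eigenfunction near a convex hole

Let $E\subset\partial K$ be the set of extreme points of $K$. It is closed, and $\partial K\setminus E$ is a union of open geodesic arcs, which we call *edges*.

We use the stereographic projection from $-p$. It sends each supporting hemisphere of $K$ to a disc of radius at least $1$. So $K$ becomes a Euclidean convex set, and its edges become circular arcs of curvature $\kappa\le1$.

Let $\Phi:\{|z|>1\}\to\mathbb C\setminus K$ be a conformal map with $\Phi(z)\sim cz$ at infinity, $c>0$. It extends to a homeomorphism of the closures, which we use to identify $\partial K$ with the unit circle. Convexity of $K$ gives $\operatorname{Re}(1+z\Phi''/\Phi')>0$ (see [Pom, Chapter 2]). By the Herglotz formula, there is a positive measure $\mu$ of mass $2$ on the circle such that
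$$\log|\Phi'(z)|=\log c+\int\log|1-\zeta/z|\,d\mu(\zeta). \tag{4.1}$$
In particular $|\Phi'|\le4c$. Along an edge, $\Phi$ extends analytically and $d\mu=\pi^{-1}\kappa|\Phi'|\,d\theta$. Therefore *the restriction of $\mu$ to the complement of $E$ has bounded density.*

The spherical metric pulls back to $e^{2\omega}|dz|^2$, where $e^\omega=2|\Phi'|/(1+|\Phi|^2)$ is bounded. Near the circle, $\hat u=u\circ\Phi$ solves $-\Delta\hat u=\lambda e^{2\omega}\hat u$, and it vanishes on the circle. Hence $\hat u$ is of class $W^{2,s}$ for all $s<\infty$, and so $C^{1,\alpha}$, up to the circle. By Hopf's lemma, $\partial_r\hat u>0$ there.

**Lemma 4.1.** *The function $|\nabla u|$ extends to a lower semicontinuous function $G:\overline\Omega\to(0,\infty]$. On a closed collar of $\partial K$ it has the form*
$$\log G(z)=f(z)+\int_E\log\frac1{|z-\zeta|}\,d\mu(\zeta),\qquad f\text{ continuous}. \tag{4.2}$$
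*On the circle, $G$ is the radial limit of $|\nabla u|$. For every continuous $\psi\in H^1(S^2)$ supported near $\partial K$,*
$$Q(u,\psi)=-\int_{\partial K}G\,\psi\,ds. \tag{4.3}$$

*Proof.* We have $|\nabla u|=e^{-\omega}|\nabla\hat u|$, and $|\nabla\hat u|$ is continuous and positive on a closed collar. Insert (4.1). The potential of a measure with bounded density is continuous, so we get (4.2) for $|z|>1$. We use (4.2) to define $G$ on the circle, and symmetry to define it along the other holes.

The potential of a positive measure is lower semicontinuous. The radial limits follow by monotone convergence, since $|z-\zeta|$ decreases as $z$ moves radially down to the circle. Finally, Green's formula gives
$$Q(u,\psi)=-\int_{|z|=1}\partial_r\hat u\;\psi\circ\Phi\,d\theta .$$
Almost everywhere on the circle we have $\partial_r\hat u=Ge^\omega$ and $ds=e^\omega d\theta$. This proves (4.3). ∎

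**Lemma 4.2.** *If $G\le M<\infty$ on $E$, then $\limsup_{z\to x}G(z)\le M$ for every $x\in E$.*

*Proof.* The potential in (4.2) is finite on $E$, so $\mu$ has no atom. Let $\mu_\delta$ be the restriction of $\mu$ to $E\cap\{|\zeta-x|<\delta\}$, and let $h_\delta$ be its potential. Then $\log G=f_\delta+h_\delta$, where $f_\delta$ is continuous near $x$.

Given $z$, let $z'$ be a nearest point of $E$. For $\zeta\in E$ we have $|z'-\zeta|\le2|z-\zeta|$. Hence $h_\delta(z)\le h_\delta(z')+\|\mu_\delta\|\log2$. As $z\to x$ we have $z'\to x$, so
$$\limsup_{z\to x}\log G(z)\le\log M+\|\mu_\delta\|\log2 .$$
It remains to let $\delta$ tend to $0$. ∎

## 5. Perturbations of the maximizer

**Proposition 5.1.** *We have $G^2\le\Lambda$ on $E$. In particular, $\Lambda>0$.*

*Proof.* Exposed points are dense in $E$ and $G$ is lower semicontinuous. So it is enough to consider an exposed point $x_0$. Assume that $G(x_0)^2>\Lambda$, and choose $0<s<s_1<G(x_0)$ with $s^2>\Lambda$.

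Near $x_0$ we have $|\nabla u|>s_1$ in $\Omega$. Following the lines of steepest descent of $u$ down to $\partial K$, we find a ball $B$ centered at $x_0$ in which
$$u\ge s_1\operatorname{dist}(\cdot,K). \tag{5.1}$$

**Cutting off a cap.** Choose a unit vector $e$ with $e\cdot x_0=0$ and $e\cdot x<0$ on $K\setminus\{x_0\}$. The stabilizer of $x_0$ in $\Gamma$ is trivial or is generated by one reflection $\sigma\in\Gamma_p$. In the second case we replace $e$ by the unit vector in the direction of $e+\sigma e$. For small $\varepsilon>0$, set
$$\ell(x)=(e+\varepsilon p)\cdot x,\qquad D=K\cap\{\ell>0\}.$$
On $S^2$ we have $\Delta\ell=-2\ell$ and $|\nabla\ell|\le1+\varepsilon$. On $D$ we have $\ell\le\varepsilon$ and $|\nabla\ell|=1+O(\varepsilon)$. The cap $D$ shrinks to $x_0$ as $\varepsilon\to0$. It contains the part of $K$ within distance $c_0\varepsilon$ of $x_0$, so $|D|\ge c_1\varepsilon^2$ by convexity.

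Let $\psi=(s\ell-u)^+$ in $B$. Suppose that $\psi(y)>0$, and let $y'$ be the point of $K$ nearest to $y$. By (5.1),
$$s_1\operatorname{dist}(y,K)<s\,\ell(y')+s(1+\varepsilon)\operatorname{dist}(y,K).$$
For small $\varepsilon$, this forces $y'\in D$ and $\operatorname{dist}(y,K)=O(\varepsilon)$. So the support of $\psi$ shrinks to $x_0$, and $\ell$ and $\psi$ are $O(\varepsilon)$ on it. We extend $\psi$ by zero. Note that $\psi\to0$ in $H^1$.

Since $u+\psi=s\ell$ on $\{\psi>0\}$, we have
$$Q(u+\psi,\psi)=s\,Q(\ell,\psi)=s(2-\lambda)\int\ell\,\psi=o(\varepsilon^2)=o(|D|).$$
On the other hand, (4.3) gives $Q(u,\psi)\le-s^2\int_{\partial K}\ell^+ds$. The divergence theorem on $D$ gives
$$(1+\varepsilon)\int_{\partial K}\ell^+ds\ \ge\ \int_D\big(|\nabla\ell|^2-2\ell^2\big)=(1+o(1))\,|D|.$$
Adding these estimates, we obtain
$$2Q(u,\psi)+Q(\psi)\le-(s^2-o(1))\,|D|. \tag{5.2}$$

The function $\psi$ is invariant under the stabilizer of $x_0$, and its distinct images under $\Gamma$ have disjoint supports. Let $v$ be the sum of $u$ and these images. Let $K_\varepsilon=K\setminus\Gamma_pD$, which is convex and $\Gamma_p$-invariant. Then $v$ vanishes on $\Gamma K_\varepsilon$. With $a=|\Gamma K|-|\Gamma K_\varepsilon|$, inequality (5.2) yields
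$$Q(v)\le-(s^2-o(1))\,a.$$

**Restoring the area.** Fix $\eta>0$ with $(1+\eta)\Lambda<s^2$, and put $t=(1+\eta)a/J$. Since $v\to u$ in $H^1$, it follows from (3.1) that
$$|F_t(\Gamma K_\varepsilon)|=|\Gamma K|+(\eta+o(1))\,a,\qquad Q(v\circ F_t^{-1})\le-\big(s^2-(1+\eta)\Lambda-o(1)\big)\,a.$$
For small $\varepsilon$, the set $F_t(K_\varepsilon)$ is therefore admissible and has larger area than $K$. This is a contradiction. ∎

## 6. The maximum principle argument

Set $P=|\nabla u|^2+\frac\lambda2u^2$ in $\Omega$. Bochner's formula on $S^2$ gives
$$\Delta P=2\,\big|\nabla^2u+\tfrac\lambda2u\,g\big|^2+(2-\lambda)|\nabla u|^2\ge0. \tag{6.1}$$

**Proposition 6.1.** *We have $P\le\Lambda$ in $\Omega$, and $G^2=\Lambda$ almost everywhere on $\partial\Omega$.*

*Proof.* By Proposition 5.1 and Lemma 4.2, $\limsup P\le\Lambda$ at every point of $\Gamma E$. Across an edge, $u$ extends by odd reflection to a solution of the same equation. So $P$ extends there to a smooth, even, subharmonic function.

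If $\sup P>\Lambda$, the supremum is attained in $\Omega$ or on an edge. By the strong maximum principle, $P$ is then constant. This contradicts its behaviour at $E$, and proves the first assertion.

In $\Omega$, the integrand of $q(u)$ is the divergence of the vector field
$$(|\nabla u|^2-\lambda u^2)\,V-2\,(V\cdot\nabla u)\,\nabla u .$$
Integrate it over the region bounded by the curve $\Phi(\{|z|=r\})$ and its images under $\Gamma$, and let $r\to1$. Both $\nabla u$ and $\Phi'$ are bounded, and $\Phi'$ has radial limits almost everywhere. The angle between $\nabla u$ and the normal to these curves tends to $0$, because $\hat u$ is $C^1$. By dominated convergence,
$$\int_{\partial\Omega}G^2\,V\cdot\nu\,ds=q(u)=\Lambda\int_{\partial\Omega}V\cdot\nu\,ds.$$
Since $G^2\le\Lambda$ and $V\cdot\nu>0$, the second assertion follows. ∎

### 6.1. Regularity of the holes

The harmonic function $\log|\Phi'|$ is bounded above by (4.1), and bounded below because $G$ is bounded. It is therefore the Poisson integral of its boundary values. By Proposition 6.1, these are given almost everywhere by
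$$|\Phi'|=\frac{1+|\Phi|^2}{2\sqrt\Lambda}\,|\nabla\hat u| .$$
The right-hand side is positive and of class $C^{0,\alpha}$. Hence $\log\Phi'$ is $C^{0,\alpha}$ up to the circle. Then $\hat u$ is $C^{2,\alpha}$, so $\log\Phi'$ is $C^{1,\alpha}$, and so on. Thus $\partial K$ is a smooth curve on which $|\nabla u|^2=\Lambda$. It is analytic by [KN].

The function $P$ is not constant. Indeed, (6.1) would otherwise force $\lambda=2$ and $\nabla^2u+ug=0$. Then $u$ would be linear and $\partial K$ would be a great circle. So $P<\Lambda$ in $\Omega$, and $\partial_\nu P<0$ on $\partial\Omega$ by Hopf's lemma.

Let $k$ be the geodesic curvature of $\partial K$. On the boundary, the equation reads $u_{\nu\nu}=-k\,u_\nu$, so $\partial_\nu P=-2k\Lambda$. Hence $k>0$. This completes the proof of Theorem 3.1. ∎

### 6.2. Conclusion

*Proof of Theorem 1.1.* Apply Theorem 3.1 with $\lambda=2$, and normalize $u$ so that $\Lambda=1$. For the polygon we take $\Gamma=\mathfrak S_n$, and for the solids we take their symmetry groups. In each case, a vertex $p$ of the polygon or solid lies on two mirrors, so it is a vertex of a tile.

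It remains to study the limit $n\to\infty$. Let $\beta_n$ be the largest latitude reached by $K$. By symmetry and convexity, $K$ contains the arc of the meridian of $p$ on which the absolute value of the latitude is at most $\beta_n$.

Assume that $\beta_n\ge\beta>0$ along a subsequence, and normalize the eigenfunctions $u_n$ in $L^2$. They vanish at $n$ equally spaced points of each parallel of the band of half-width $\beta$. By the Poincaré inequality on these parallels, their $L^2$ norm on the band is $O(1/n)$. A weak limit of $u_n$ then vanishes on the band, is nonzero, and has Rayleigh quotient at most $2$. This is impossible, since a cap smaller than a hemisphere has first eigenvalue greater than $2$. Hence $\beta_n\to0$. As the holes contain the vertices of the $n$-gon, their union converges to the equator. ∎

*Proof of Corollary 1.2.* Let $X=\nabla u+u\,x$ on $\overline{\Omega_n}$. This is the restriction of $\nabla U$, whose components are harmonic and homogeneous of degree $0$. So $X$ is harmonic.

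Its differential $dX=\nabla^2u+ug$ is a traceless symmetric endomorphism of $x^\perp$. Hence $X$ is a branched conformal minimal immersion with unit normal $x$.

We have $|X|^2=P<1$ in $\Omega_n$. On the boundary, $X=\nu$ and $dX(\nu)=-k\,\nu$. Thus $X$ is an immersion near the boundary and meets $S^2$ orthogonally.

The branch points are the zeros of the holomorphic quadratic differential $(\nabla^2u)^{2,0}$, which is real and nonzero along the boundary. It extends to the double of $\Omega_n$, which has genus $n-1$, and it has $4n-8$ zeros there. Half of them lie in $\Omega_n$. ∎

## 7. Cones with finite symmetry group in higher dimensions

Set $m=d-1$, and define $Q$ on $S^m$ as in section 3, with $\lambda=m$. Norms without a subscript are $H^1$ norms.

Among the nonzero $\Gamma$-invariant functions $v\ge0$ in $H^1(S^m)$ with $Q(v)\le0$, we minimize $|\{v>0\}|$. After normalizing in $L^2$, the direct method gives a minimizer $u$. Let $\Omega=\{u>0\}$. Since points have zero capacity, $0<|\Omega|<|S^m|$.

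Let $A$ be an invariant set with $0<|A|<|S^m|$. Since $\mathbf 1_A$ is not constant, there is a smooth vector field $V$ with $\int_A\operatorname{div}V=1$. After averaging, we may assume that $V$ is equivariant. Its flow decreases $|A|$ for small negative times. By minimality of $u$, it follows that
$$Q(v)\ge0\quad\text{for every invariant }v\ge0\text{ with }|\{v>0\}|\le|\Omega|. \tag{7.1}$$
In particular $Q(u)=0$. Taking $v=(u-t\varphi)^+$, with $\varphi\ge0$ invariant, gives $\Delta u+mu\ge0$. So $u$ is bounded.

Fix such a field $V$ for $A=\Omega$. Define $F_t$ and $q$ as in (3.1), and put $\Lambda=-q(u)$.

**Lemma 7.1.** *Let $v\ge0$ be in $H^1(S^m)$, not necessarily invariant, and let $\delta=|\{v>0\}\,\triangle\,\Omega|$. If $\delta$ and $\|v-u\|$ are small enough, then*
$$Q(v)+\Lambda\big(|\{v>0\}|-|\Omega|\big)\ge-C\delta\,\big(\delta+\|v-u\|\big). \tag{7.2}$$

*Proof.* Assume first that $v$ is invariant. By (3.1), there is $t=|\Omega|-|\{v>0\}|+O(\delta^2)$ such that $|F_t(\{v>0\})|=|\Omega|$. Apply (7.1) to $v\circ F_t^{-1}$, and use (3.1) together with $q(v)=-\Lambda+O(\|v-u\|)$. This gives (7.2).

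In general, for each chamber $T$ of $\Gamma$, let $v^T$ be the invariant function equal to $v$ on $T$. It belongs to $H^1$ because $\Gamma$ is generated by reflections. The left-hand side of (7.2) for $v$ is the average over $T$ of the left-hand sides for the $v^T$. The errors for the $v^T$ are bounded by a constant times the error for $v$. ∎

**Lemma 7.2.** *We have $\Lambda>0$.*

*Proof.* Assume that $\Lambda\le0$. Let $B$ be a ball of small radius $r$, and let $b(B)$ be the mean of $u$ over $B$ divided by $r$. Suppose that $b(B)>0$.

Let $v$ solve $\Delta v+mv=0$ in $B$, with $v=u$ outside $B$. Then $v\ge u$, and $v>0$ in $B$, so $\delta=|B\setminus\Omega|$. Moreover,
$$Q(v)=-Q(v-u)\le-c\,\|v-u\|^2,$$
and $\|v-u\|$ is small when $r$ is small. So (7.2) gives $\|v-u\|\le C\delta$.

By the mean value property, Harnack's inequality and a barrier, $v\ge c\,b(B)\operatorname{dist}(\cdot,\partial B)$ in $B$. Since $v-u=v$ on $B\setminus\Omega$, Hardy's inequality gives $\|v-u\|^2\ge c\,b(B)^2\delta$. We conclude that
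$$|B\setminus\Omega|=0\qquad\text{or}\qquad|B\setminus\Omega|\ge c\,b(B)^2. \tag{7.3}$$

At a Lebesgue point where $u>0$, we have $b(B)\to\infty$ as $r\to0$. So the first alternative holds there for some small $r$, which we now fix. The set of centers of the balls of radius $r$ with $|B\setminus\Omega|=0$ is nonempty and closed. By (7.3), it is also open. Hence $|\Omega|=|S^m|$, a contradiction. ∎

We use the following theorem of G. David, M. Engelstein and T. Toro [DT], [DET].

*Let $\rho$ be a Hölder continuous function on a domain of $\mathbb R^m$, bounded below by a positive constant, and let $I_B(v)=\int_B\big(|\nabla v|^2+\rho^2\mathbf 1_{\{v>0\}}\big)$. Assume that $u\ge0$ satisfies $I_B(u)\le(1+Cr)\,I_B(v)$ whenever $B$ is a ball of radius $r$ and $v-u\in H^1_0(B)$. Then $u$ is locally Lipschitz. Near each point of $\partial\{u>0\}$ outside a closed set of dimension at most $m-k^*$, the set $\{u>0\}$ is a domain of class $C^{1,\alpha}$. The exceptional set is empty if $m<k^*$.*

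*Proof of Theorem 1.3.* For a ball $B\subset S^m$ of small radius $r$, set
$$\mathcal E(v)=\int_B|\nabla v|^2+\Lambda\,|\{v>0\}\cap B|.$$
Let $v\ge0$ be equal to $u$ outside $B$, with $\mathcal E(v)\le\mathcal E(u)$, and let $w=u-v$. By Lemma 7.2 and the Poincaré inequality,
$$\delta\le|\{w\ne0\}|\le C\min\big(r^m,\mathcal E(u)\big),\qquad\|w\|^2\le C\,\mathcal E(u),\qquad\|w\|_{L^2}^2\le Cr^2\,\mathcal E(u).$$
Since $m\ge2$, the right-hand side of (7.2) is at least $-Cr\,\mathcal E(u)$. Since $u$ is bounded,
$$\int(u^2-v^2)\le C\,|\{w\ne0\}|^{1/2}\,\|w\|_{L^2}\le Cr\,\mathcal E(u).$$
Thus (7.2) gives $\mathcal E(u)\le(1+Cr)\,\mathcal E(v)$.

In a stereographic chart, the conformal factor varies over $B$ by a factor $1+O(r)$. So the theorem above applies, with $\rho$ equal to $\sqrt\Lambda$ times this conformal factor. Hence $u$ is continuous, and $\partial\Omega$ is $C^{1,\alpha}$ outside a set of the stated size.

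By (7.1), $\Delta u+mu=0$ in the open set $\Omega$. Near a regular point of $\partial\Omega$, apply (7.2) to the images of $u$ under the flow of an arbitrary vector field supported there. The right-hand side is $o(t)$, so Hadamard's formula gives $|\nabla u|^2=\Lambda$ on $\partial\Omega$. The regular part of $\partial\Omega$ is then analytic by the hodograph method [KN]. We set $U(x)=\Lambda^{-1/2}|x|\,u(x/|x|)$.

Finally, the symmetry group of $U$ is a closed subgroup of $O(d)$ containing $\Gamma$. Its Lie algebra is a $\Gamma$-invariant subspace of $\mathfrak{so}(d)\simeq\bigwedge^2\mathbb R^d$. By a theorem of Steinberg [Bou, Ch. V, §2, Ex. 3], the exterior powers of an irreducible reflection representation are irreducible. The Lie algebra is not all of $\mathfrak{so}(d)$, because $u$ is not constant. So it is zero, and the symmetry group is finite. ∎
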